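\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Petal}{\mathrm{Petal}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\tO}{\tilde{O}}

\title{Random Petals: Tight Low-Stretch Spanning Trees\\ in Near-Linear Time and Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a simple algorithm that samples a spanning tree of a weighted graph with optimal expected stretch $O(\log n)$, in expected time $O(m\log n)$. The best stretch previously achieved by a spanning tree in near-linear time was $O(\log n\log\log n)$, by Abraham and Neiman. Hajiaghayi recently obtained $O(\log n)$ in polynomial time and left near-linear time open.

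For polynomially bounded weights, we also reduce the construction to polylogarithmically many approximate shortest path computations. This gives spanning trees of optimal stretch in the parallel, distributed and semi-streaming models. Kyng, Probst Gutenberg and Rieder [FOCS'25] obtained these bounds for trees that need not be subgraphs of the input.

The algorithm carves petals with exponentially distributed radii, and chooses their targets with an exponential bias away from the root. The bias makes petals behave like random-shift clusters, whose losses telescope across distance scales.
\end{abstract}

\section{Introduction}

Replacing a graph by a random tree with roughly the same distances is a basic reduction in graph algorithms. Let $G=(V,E,w)$ be a connected graph with $n$ vertices, $m$ edges and positive weights. A random tree $T$ has \emph{expected stretch} $\alpha$ if, for all $u,v\in V$, we have $\dist_T(u,v)\ge\dist_G(u,v)$ and $\E[\dist_T(u,v)]\le\alpha\dist_G(u,v)$. Some applications accept any such tree. Others, such as preconditioning Laplacian systems \cite{KMP11}, need a spanning tree of $G$.

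\paragraph{Probabilistic tree embeddings.} If $T$ may use new vertices and edges, the optimal stretch is $\Theta(\log n)$ \cite{Bar96,FRT04}. Kyng, Probst Gutenberg and Rieder \cite{KPR25} showed how to sample such a tree in time $O(m\log n)$ when the weights are polynomially bounded. They also gave parallel, distributed and streaming implementations that are efficient up to polylogarithmic factors. Their trees are not subgraphs of $G$.

\paragraph{Low-stretch spanning trees.} Alon, Karp, Peleg and West \cite{AKPW95} conjectured that spanning trees achieve stretch $O(\log n)$, which would match their lower bound. After the work of \cite{EEST08,ABN08}, Abraham and Neiman \cite{AN19} obtained average stretch $O(\log n\log\log n)$ in time $O(m\log n\log\log n)$. Hajiaghayi \cite{Haj26} recently proved the conjecture. His construction takes polynomial time, and he leaves a near-linear running time open. The known parallel and distributed constructions lose further logarithmic factors in the stretch \cite{BEGL19,REGH22}.

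\paragraph{Random shifts and petals.} We build on two ideas. The first is the random-shift decomposition \cite{MPX13}. At scale $D$, it separates an edge $e$ with probability $O(w(e)/D)$, but a vertex may lie at distance $\Omega(D\log n)$ from its center. The insight of \cite{KPR25}, and earlier of \cite{HW16,CD21}, is that this loss is small on average over the scales.

The second is the petal decomposition \cite{AN19}. A petal is a region around a piece of a shortest path, called a highway, that leads from a target vertex toward the root. The highway is kept in the tree and counted at half its length. The saving pays for the detours that vertices make to reach it.

\subsection{Our Contribution}

We show that petals can be sampled so that the random-shift analysis applies to them. The obstacle is that a petal contains everything behind its highway. A petal near the root can therefore capture a distant vertex $x$ without bringing it much closer to a root.

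At scale $D$, we choose the target $t$ with probability proportional to $e^{h(t)/2D}$, where $h$ is the distance from the root. We give its petal an untruncated exponential radius with mean $D$. The law of the target that captures $x$ then decays exponentially with the distance from $x$, like the law of a random-shift center. This yields the following hierarchy.

\begin{theorem}\label{thm:hier}
Let $G$ have weights in $[1,W]$ and let $L=\lceil\log_2(nW)\rceil$. Algorithm~\ref{alg:exact} computes a spanning tree $T$ and successively finer partitions $\C_L=\{V\},\C_{L-1},\dots,\C_0$ into rooted clusters. Together with $\C_l$, it determines a number $s_l(x)$ for every vertex $x$, such that:
\begin{enumerate}
\item the distance in $T$ from $x$ to the root of its cluster in $\C_l$ is $O(s_l(x))$;
\item conditioned on all choices up to $\C_l$, an edge $e$ inside a cluster of $\C_l$ is separated by $\C_{l-1}$ with probability $O(w(e)/2^l)$;
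\item $\E\big[\sum_{l=0}^{L}s_l(x)/2^l\big]=O(\log(nW))$ for every $x$.
\end{enumerate}
\end{theorem}

Algorithm~\ref{alg:exact} carves one petal at a time, using exact single-source shortest paths (SSSP). We then show how to obtain the same guarantees from polylogarithmically many batches of petals and approximate SSSP. This gives our main result. Throughout, $\tO(\cdot)$ hides factors polylogarithmic in $n$.

\begin{theorem}[Main Result for Low-Stretch Spanning Trees]\label{thm:main}
A spanning tree of $G$ with expected stretch $O(\log n)$ can be sampled
\begin{enumerate}
\item in expected time $O(m\log n)$ in the sequential model, for arbitrary positive weights.
\end{enumerate}
If the weights lie in $[1,\mathrm{poly}(n)]$, it can also be sampled
\begin{enumerate}\setcounter{enumi}{1}
\item with $\tO(m)$ work and $\tO(1)$ depth in the PRAM model;
\item in $\tO(\sqrt n+\mathrm{HopDiam}(G))$ rounds in the CONGEST model, where $\mathrm{HopDiam}(G)$ is the unweighted diameter;
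\item with $\tO(1)$ passes and $\tO(n)$ space in the semi-streaming model.
\end{enumerate}
\end{theorem}

This extends the tree embedding theorem of \cite{KPR25} to spanning trees in all four of its models. It answers the running time question of \cite{Haj26}, and removes the $\log\log n$ factor from both the stretch and the running time of \cite{AN19}. Unlike the construction of \cite{Haj26}, ours is randomized. Unlike \cite{KPR25}, we bound the sequential time only in expectation and make no claim about message complexity.

\paragraph{Roadmap.} Section~\ref{sec:exact} proves Theorem~\ref{thm:hier}, and Section~\ref{sec:approx} gives the version with approximate SSSP. Section~\ref{sec:tree} derives Theorem~\ref{thm:main}. Further related work is discussed in Appendix~\ref{sec:related}.

\section{Preliminaries}

\paragraph{Graphs.} Graphs are undirected. We write $\dist_X$ for the distance in the induced subgraph $G[X]$, and $w(P)$ for the weight of a path $P$. A function on the vertices is $c$-Lipschitz if it changes along each edge by at most $c$ times the length of the edge. Until the last part of Section~\ref{sec:tree}, weights lie in $[1,W]$. The symbol $\log$ denotes the natural logarithm. ``W.h.p.'' means with probability $1-n^{-c}$, for a constant $c$ of our choice.

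\paragraph{Exponential distribution.} $\Exp(D)$ is the exponential distribution with mean $D$. We use the following consequence of its memorylessness.

\begin{lemma}[{\cite[Lemma 4.4]{MPX13}}]\label{lem:mpx}
Let $d_1,\dots,d_k$ be reals and let $\delta_1,\dots,\delta_k\sim\Exp(D)$ be independent. The two smallest values among the $d_i-\delta_i$ differ by at most $c$ with probability at most $c/D$.
\end{lemma}

\paragraph{Model.} Sequential bounds are for the word RAM. As is usual for random shifts, we treat random variables and weights as reals that can be sampled and manipulated in unit time. In Section~\ref{sec:approx}, all error tolerances are at least $1/\mathrm{poly}(n)$, so $O(\log n)$ bits per number suffice.

\section{Random Petals via Exact SSSP}\label{sec:exact}

In this section we prove Theorem~\ref{thm:hier}. The definitions include an accuracy parameter $0\le\epsilon\le1/7$ for later use. Here $\epsilon=0$.

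\paragraph{Clusters and frames.} A \emph{cluster} is a pair $(X,P)$, where $G[X]$ is connected and $P$ is a path in $G[X]$. We call $P$ the \emph{highway} and its first vertex $p$ the \emph{root}. Let $w_P$ be $w$ with the weights on $P$ halved. The \emph{height} of $x\in X$ is its distance from $p$ in $G[X]$ under $w_P$. The \emph{size} of $x$ is its height plus $w(P)$.

A \emph{frame} consists of lengths $\ell$ on $G[X]$ with $w_P\le\ell\le(1+\epsilon)w_P$, and a shortest path tree from $p$ under $\ell$. We write $d$ for distances under $\ell$ in the current cluster, and $h(x)=d(p,x)$. We write $q\preceq t$ if $q$ lies on the tree path from $p$ to $t$. For $\epsilon=0$, $h$ is the height.

We maintain that each subpath of $P$ has weight at most $1+\epsilon$ times the distance $\dist_X$ between its ends. Since $(1+\epsilon)^2<2$, this forces $P$ to be a path of the tree in every frame. Each new highway will be a subpath of the old one, or a tree path that avoids the old one. In both cases the invariant is preserved.

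\paragraph{Petals.} For a \emph{target} $t$ and an \emph{apex height} $0\le a<h(t)$, define
\[
\rho_t(x)=\max_{q\preceq t}\big\{2h(x)-h(q)-2d(q,x)\big\},\qquad \Petal(t,a)=\{x:\rho_t(x)>a\}.
\]
Equivalently, $x$ is in the petal if $\frac{a+h(q)}2+d(q,x)<h(x)$ for some $q\preceq t$. That is, $x$ benefits from halving the path to $t$ above height $a$. These are the petals of \cite{AN19}.

\begin{lemma}[Petal Geometry]\label{lem:geo}
For all $t$ and $x$:
\begin{enumerate}
\item[(a)] $0\le\rho_t(x)\le\min\{h(x),h(t)\}$, and $\rho_t(q)=h(q)$ for $q\preceq t$.
\item[(b)] $\rho_t$ is $4$-Lipschitz and does not decrease from a parent to its child.
\item[(c)] If $q$ attains the maximum for $x$, then $\rho_t\ge\rho_t(x)$ along every shortest $q$--$x$ path.
\item[(d)] $d(t,x)\le h(x)+h(t)-2\rho_t(x)\le7d(t,x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The term for $q=p$ is $0$. Since $h(x)\le h(q)+d(q,x)$, the term for $q$ is at most $\min\{h(q),h(x)\}$, with equality if $x=q$. This gives (a). Each term has both properties in (b). For $y$ on a shortest $q$--$x$ path, $h(y)-d(q,y)\ge h(x)-d(q,x)$, which gives (c).

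For (d), let $q$ attain the maximum, so that $h(q)\ge\rho_t(x)$. Then $d(t,q)=h(t)-h(q)\le h(t)-\rho_t(x)$. Also $2d(q,x)=2h(x)-h(q)-\rho_t(x)\le2(h(x)-\rho_t(x))$. Together these give the lower bound. The term for $q=t$ gives the upper bound $3(h(t)-h(x))+4d(t,x)\le7d(t,x)$.
\end{proof}

To \emph{carve} $U=\Petal(t,a)$, let $u$ be the first vertex on the tree path from $p$ to $t$ with $h(u)>a$, and let $z$ be its parent. We add the edge $zu$ to $T$ and make $U$ a new cluster, whose highway is the tree path from $u$ to $t$. By Lemma~\ref{lem:geo}, $U$ is connected and closed under taking descendants, and $z\notin U$. The \emph{remainder} $X\setminus U$ therefore keeps its root, its tree and the function $h$. Its highway is $P\setminus U$.

\begin{algorithm}[ht]
\caption{\textsc{RandomPetals}$(G)$}\label{alg:exact}
$T\gets\emptyset$. Start with one cluster $(V,P)$, where $P$ is an arbitrary single vertex.\\
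\For{level $l=L,L-1,\dots,1$, with $D=2^l$}{
 \While{some cluster $(X,P)$ has $w(P)>D$}{
  Let $t$ be the last vertex of $P$. Draw $a$ uniformly from $[\frac12h(t),\frac34h(t)]$ and carve $\Petal(t,a)$.\label{ln:short}
 }
 \ForEach{cluster $(Y,P)$ present at this point}{
  \While{true}{
   Draw $t\in Y$ with probability proportional to $e^{h(t)/2D}$.\\
   Draw $r\sim\Exp(D)$ and set $a\gets h(t)-r$.\\
   \lIf{$a<D$}{stop this loop.}
   Carve $\Petal(t,a)$ and let $Y$ be the remainder.\label{ln:carve}
  }
 }
}
Add the shortest path tree of every cluster to $T$ and \Return $T$.
\end{algorithm}

We call Line~\ref{ln:short} a \emph{shortening}. Both highways that it produces have weight at most $\frac34w(P)$. A petal in Line~\ref{ln:carve} contains its target. It avoids $P$, because its vertices have height above $D$.

Let $\C_l$ be the partition at the start of level $l$, and let $\C_0$ be the final partition. Let $s_l(x)$ be the size of $x$ in $\C_l$.

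\paragraph{Distances to roots (Proof of the first property).} We isolate what the argument needs. A \emph{move with loss $\zeta$} removes a set $U\not\ni p$ that is closed under taking descendants, and splits $U$ into new clusters. The root $u$ of each new cluster must have its parent $z$ outside $U$, and $zu$ is added to $T$. Writing $h'$ for heights in the new cluster, we require one of the following:
\begin{itemize}
\item[(M1)] the new cluster avoids $P$, and its vertices satisfy $h'(x)+\frac12(h(u)+h(z))\le h(x)+\zeta$;
\item[(M2)] its highway is $P\cap U$, and its vertices satisfy $h'(x)+\frac12h(u)\le h(x)+\zeta$.
\end{itemize}

\begin{lemma}[Moves]\label{lem:move}
Let $A\ge4$. Suppose that $T$ restricts to a spanning tree of the remainder and of each new cluster, and contains their highways. Suppose also that distances in $T$ to their roots are at most $Ah$ in the remainder, and at most $Ah'$ in the new clusters. Then $T$ restricts to a spanning tree of $X$ that contains $P$, and $\dist_T(x,p)\le A(h(x)+\zeta)$ for all $x\in U$.
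\end{lemma}
\begin{proof}
Each new cluster is attached by one edge. If $P$ meets $U$, it consists of two highways and one such edge. In case (M1), we have $w(zu)\le2(h(u)-h(z))$, and so
\[
\dist_T(x,p)\le Ah'(x)+w(zu)+Ah(z)\le A\big(h'(x)+\tfrac12(h(u)+h(z))\big).
\]
In case (M2), the path from $u$ to $p$ runs along $P$. Hence $\dist_T(x,p)\le Ah'(x)+2h(u)\le A(h'(x)+\frac12h(u))$.
\end{proof}

Carving is a move with loss $0$. Indeed, by Lemma~\ref{lem:geo}(c), each $x\in U$ is joined inside $U$ to a vertex $q$ of the new highway by a path of length at most $h(x)-\frac12(a+h(q))$. In Line~\ref{ln:carve} the path from $u$ to $q$ is halved for the first time, so
\begin{equation}\label{eq:m1}
h'(x)\le\tfrac12(h(q)-h(u))+h(x)-\tfrac12(a+h(q))=h(x)-\tfrac12(a+h(u)).
\end{equation}
This gives (M1), as $a\ge h(z)$. In a shortening that path was already halved, so
\begin{equation}\label{eq:m2}
h'(x)\le h(q)-h(u)+h(x)-\tfrac12(a+h(q))\le h(x)-h(u)+\tfrac12(h(t)-a).
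\end{equation}
This gives (M2), as $h(t)-a\le a<h(u)$.

In a final cluster, the tree contains $P$ and $\dist_T(x,p)\le2h(x)$. Backward induction with Lemma~\ref{lem:move} shows that $T$ is a spanning tree, and that
\begin{equation}\label{eq:root}
\dist_T(x,p)\le4h(x)\quad\text{in every cluster that ever occurs.}
\end{equation}

\paragraph{Separation probabilities (Proof of the second property).} Fix an edge $e=xy$. A petal separates $e$ only if $a$ lies between $\rho_t(x)$ and $\rho_t(y)$, and these differ by at most $4w(e)$. In a shortening, $a$ is uniform on an interval of length $w(P)/8$, so the probability is at most $32w(e)/w(P)$. The weights $w(P)$ decrease geometrically and exceed $D$. Hence all shortenings contribute $O(w(e)/D)$.

Now consider an iteration of the inner loop, and condition on $t$. Since $\rho_t(x)\le h(t)$, memorylessness gives
\[
\Pr[\rho_t(y)\le a<\rho_t(x)]\le\frac{4w(e)}D\cdot\Pr[a<\rho_t(x)].
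\]
If $a<\rho_t(x)$, then $x$ leaves $Y$ or the loop stops. This happens at most once per level. Summing over the iterations, and over both orders of $x$ and $y$, gives $8w(e)/D$.

\paragraph{Sizes (Proof of the third property).} Fix $x$ and an iteration of the inner loop with $x\in Y$. We say that $x$ \emph{finishes} the level if the loop stops or $x$ lies in the petal. This happens exactly when $a<b_t(x)$, where
\[
b_t(x)=\min\{h(t),\max\{\rho_t(x),D\}\}.
\]
The pair $(t,a)$ has density proportional to $e^{(a-h(t)/2)/D}$ on $a<h(t)$. Conditioned on $x$ finishing, we therefore have $b_t(x)-a\sim\Exp(D)$, and $t$ has the distribution
\[
\pi_x(t)\propto e^{(b_t(x)-h(t)/2)/D}\propto e^{-\sigma_t/2D},\qquad\text{where }\sigma_t=h(x)+h(t)-2b_t(x)+2D.
\]
Since $\rho_t(x)\le b_t(x)\le\rho_t(x)+D$, Lemma~\ref{lem:geo}(d) gives $d(t,x)\le\sigma_t\le7d(t,x)+2D$. This comparison is the purpose of the bias $e^{h(t)/2D}$. Define
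\[
Z(Y,r)=\sum_{t\in Y}e^{-\dist_Y(t,x)/r},\qquad\kappa(Y,D)=\log\frac{Z(Y,8D)}{Z(Y,D/4)}\in[0,\log n].
\]

\begin{lemma}[Distance to the Target]\label{lem:gibbs}
We have $\E_{t\sim\pi_x}[e^{\sigma_t/4D}]\le e^{1+\kappa(Y,D)}$, and hence $\E_{t\sim\pi_x}[\sigma_t]\le4D(1+\kappa(Y,D))$.
\end{lemma}
\begin{proof}
The first expectation equals $\sum_te^{-\sigma_t/4D}\big/\sum_te^{-\sigma_t/2D}$. Since $\frac12\dist_Y\le d\le\frac87\dist_Y$, the numerator is at most $Z(Y,8D)$ and the denominator is at least $Z(Y,D/4)/e$. The second claim follows by Jensen's inequality.
\end{proof}

\begin{lemma}[Sum over Scales]\label{lem:tele}
If $Y_L\supseteq Y_{L-1}\supseteq\dots\supseteq Y_j\ni x$, then $\sum_{l=j}^L\kappa(Y_l,2^l)\le5\log n$.
\end{lemma}
\begin{proof}
Shrinking $Y$ removes terms and increases distances, so $Z(Y_{l-5},8\cdot2^{l-5})\le Z(Y_l,2^l/4)$. Thus every numerator except the top five is cancelled by a denominator. All values of $Z$ lie in $[1,n]$.
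\end{proof}

When $x$ finishes, its new size is at most
\begin{equation}\label{eq:size}
h(x)+h(t)-2a+2D=\sigma_t+2(b_t(x)-a).
\end{equation}
Indeed, if $x$ lies in the petal, its new height is at most $h(x)-a$ by \eqref{eq:m1}, and the new highway has weight at most $h(t)-a$. If the loop stops, its size is at most $h(x)+D$, while $a<D$ and $a\le h(t)$.

Let $Y_l$ be the set $Y$ at the start of the iteration in which $x$ finishes level $l$. Lemma~\ref{lem:gibbs} and \eqref{eq:size} give $\E[s_{l-1}(x)]\le2^l\,\E[6+4\kappa(Y_l,2^l)]$. The sets $Y_l$ are nested and $s_L(x)\le2^L$. By Lemma~\ref{lem:tele},
\[
\E\Big[\sum_{l=0}^Ls_l(x)/2^l\Big]\le1+12L+40\log n.
\]
This completes the proof of Theorem~\ref{thm:hier}.

\section{Random Petals via Approximate SSSP}\label{sec:approx}

Now let $W=\mathrm{poly}(n)$. We obtain the guarantees of Theorem~\ref{thm:hier}, up to a small failure probability, in polylogarithmically many \emph{steps}. A step computes a frame, or performs a move, in all clusters at once. Frames come from the following result. Appendix~\ref{sec:smooth} recalls its proof, because we need the form of the auxiliary graphs.

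\begin{lemma}[\cite{RHM23}]\label{lem:strong}
Let $H$ have lengths $\ell$ in $[\frac12,\mathrm{poly}(n)]$ and a given source. One can compute lengths $\ell\le\ell'\le(1+\epsilon)\ell$, together with exact distances and a shortest path tree under $\ell'$. This takes $O(\log n)$ calls to $(1+\Theta(\epsilon/\log n))$-approximate SSSP, on reweighted subgraphs of $H$ with one added vertex.
\end{lemma}

\paragraph{Parameters.} Let $C$ be a large constant, and let $N=O(\log^4n)$ bound the number of steps. We will see that $N$ does not depend on the accuracy. With a still larger constant $C'$, we use at scale $D$ the parameters
\[
R=CD\log n,\qquad\eta=\frac D{C'N\log^2n},\qquad\epsilon=\frac\eta{100R}.
\]
Note that $\epsilon=1/\mathrm{polylog}(n)$ is the same at all scales.

\paragraph{Sources and estimates.} A \emph{source} is a label $i$ with a set of vertices $q$, each carrying an offset $o_i(q)\ge0$. It defines the function $f_i(x)=\min_q\{o_i(q)+d(q,x)\}$. The minimum $f$ of any collection of the $f_i$ is a distance from a virtual vertex. Join this vertex also to all vertices at length $R$, apply Lemma~\ref{lem:strong}, and divide by $1+\epsilon$. We obtain a $1$-Lipschitz \emph{estimate} $\tilde f$ with
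\[
\min\{f,R\}-\eta/10\le\tilde f\le f.
\]
(To keep lengths bounded below, add $1$ to all virtual edges and subtract it afterwards.)

With $O(\log n)$ such computations, we get estimates $\tilde f_{-i}$ of all the functions $f_{-i}=\min_{j\ne i}f_j$. For each bit position and bit value, estimate the minimum over the labels with that bit. Then let $\tilde f_{-i}$ be the minimum of the estimates for the bits that $i$ does not have.

\paragraph{Assigning vertices to sources.} Approximate Voronoi cells may separate short edges too often. We repair this by fixing only the vertices whose choice is clear and repeating on the others, in the spirit of \cite{BEL20}. The \emph{margin} of $x$ is the gap between the two smallest values $f_i(x)$, or $\infty$ if only one is finite.

\begin{lemma}[Assignment]\label{lem:assign}
Suppose $F=\min_if_i\le R/2$ everywhere. With $\tO(1)$ uses of Lemma~\ref{lem:strong}, we can w.h.p.\ label all vertices so that:
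\begin{enumerate}
\item[(a)] each $x$ with label $i$ is reached from a vertex $q$ of source $i$ by a path that is entirely labeled $i$, and $o_i(q)$ plus its length is at most $F(x)+O(\eta\log^2n)$;
\item[(b)] each $x$ with margin at least $3\eta$ gets the label that minimizes $f_i(x)$;
\item[(c)] the endpoints of an edge $e$ get different labels with probability $O(\ell(e)/\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first describe one round. Apply Lemma~\ref{lem:strong} from a virtual vertex representing all sources. This gives a tree and values $F\le\hat F\le F+\eta/10$. Let $i(x)$ be the source at which the tree path to $x$ starts, and put $\mu(x)=\tilde f_{-i(x)}(x)-\hat F(x)$. Draw $\tau$ uniformly from $[\eta,2\eta]$, and give $x$ the label $i(x)$ if $\mu(x)\ge\tau$.

From a parent to its child, $\hat F$ grows by at least the edge length, and $\tilde f_{-i}$ grows by at most that much. So the whole tree path of a labeled vertex receives the same label. If $x$ has margin at least $3\eta$, then $i(x)$ is the minimizer and $\mu(x)\ge2\eta$. This gives (b).

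Consider an edge $e=xy$. If $i(x)=i(y)$, then $|\mu(x)-\mu(y)|\le3\ell(e)$. Otherwise $\tilde f_{-i(x)}(x)\le\hat F(y)+\ell(e)\le\hat F(x)+3\ell(e)$, so $\mu(x)\le3\ell(e)$, and likewise $\mu(y)\le3\ell(e)$. In either case, the round labels an endpoint without giving both the same label with probability at most $3\ell(e)/\eta$.

Later rounds work in the graph induced by the unlabeled vertices. For a labeled vertex $z$, let $\phi(z)$ be the offset plus the length of its path. Every unlabeled neighbor $x$ of $z$ joins the source of $z$'s label, with offset $\phi(z)+\ell(zx)$. For the current round only, we add $\Delta-\delta_i$ to all offsets of label $i$. Here the $\delta_i\sim\Exp(6\eta)$ are independent, and $\Delta=O(\eta\log n)$ exceeds all of them w.h.p.

By Lemma~\ref{lem:mpx}, each remaining vertex now has margin at least $3\eta$, and so is labeled, with probability at least $1/2$. Hence $O(\log n)$ rounds suffice w.h.p. An edge takes part in $O(1)$ rounds in expectation, which gives (c).

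For (a), suppose $\phi\le F+\beta$ on the labeled vertices. Follow the optimal path of an unlabeled $x$ back to its last labeled vertex, if there is one. This shows that $x$ has a source of value at most $F(x)+\beta$ before the delays are added. Each round therefore increases $\beta$ by at most $\Delta+\eta/10$. In particular, all relevant distances stay below $R-3\eta$.
\end{proof}

\paragraph{Carving many petals.} Consider a cluster $(Y,P)$ with a frame in which $h\le R/4$. Let $K$ be a set of targets with apex heights $D/4\le a_t<h(t)$, and put $g_t=\rho_t-a_t$. Give source $t$ the vertices $q\preceq t$, with offsets $\frac12(a_t+h(q))$. Then
\begin{equation}\label{eq:fg}
f_t=h-g_t/2.
\end{equation}
Call $x$ \emph{$s$-clear} in either of two cases. The first is that $g_t(x)<-s$ for all $t\in K$. The second is that some $t$ has $g_t(x)>s$, and $g_t(x)>g_{t'}(x)+s$ for all $t'\ne t$.

\begin{lemma}[Simultaneous Carving]\label{lem:carve}
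Assume that $g_{t'}(t)\le-D/2$ for all distinct $t,t'\in K$. Assume also that either
\begin{enumerate}
\item[(i)] $w(P)\le D$ and all $a_t\ge D$, or
\item[(ii)] $K$ consists of the last vertex $t$ of $P$, and $a_t\ge h(t)/2$.
\end{enumerate}
With $\tO(1)$ uses of Lemma~\ref{lem:strong}, we can w.h.p.\ perform a move with loss $O(\eta\log^2n)$. It creates a \emph{petal cluster} for each $t\in K$, whose highway is a tree path ending at $t$. It may also create \emph{stray clusters}, whose highways are single vertices. Moreover:
\begin{enumerate}
\item[(a)] All removed vertices have $h\ge D/5$. The root $u$ of the petal cluster of $t$ and its parent $z$ satisfy $h(z)\le a_t<h(u)+4\eta$.
\item[(b)] In case (i), each $x$ in the petal cluster of $t$ has $g_t(x)\ge-D$ and size at most $h(x)+h(t)-2a_t+D$.
\item[(c)] An $8\eta$-clear vertex stays in the remainder in the first case of the definition, and joins the petal cluster of $t$ in the second.
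\item[(d)] An edge $e=xy$ is separated with probability $O(\ell(e)/\eta)$, and never if $x$ is $(8\eta+8\ell(e))$-clear.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tilde f$ be an estimate of $\min_tf_t$. Draw $\tau$ uniformly from $[0,\eta]$ and remove $U=\{x:\tilde f(x)<h(x)+\tau\}$. Since $\tilde f$ is $1$-Lipschitz, $U$ is closed under taking descendants, and it separates $e$ with probability at most $2\ell(e)/\eta$. By \eqref{eq:fg},
\[
\{x:\max_tg_t(x)>0\}\subseteq U\subseteq\{x:\max_tg_t(x)>-4\eta\}.
\]
Every $x\in U$ thus has $h(x)\ge\rho_t(x)>a_t-4\eta\ge D/5$ for some $t$. So $p\notin U$, and in case (i) the set $U$ avoids $P$.

A \emph{portal} is a vertex of $U$ whose parent is not in $U$. Let $Q_t$ be the part of the tree path to $t$ that lies in $U$. It starts at a portal. Apply Lemma~\ref{lem:assign} in $G[U]$, with the sources $t\in K$ restricted to $Q_t$. Add one further source for each portal $u$, consisting of $u$ with offset $h(u)+10\eta$.

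Every portal source has value at least $h(x)+10\eta$ at $x$, with equality for the portal above $x$. Source $t$ has value at least $h(x)-g_t(x)/2$. Equality holds if $g_t(x)>0$, by Lemma~\ref{lem:geo}(c). Together with Lemma~\ref{lem:assign}(b), these facts give (c).

For $q\in Q_t$ and $t'\ne t$, we have $g_{t'}(q)\le g_{t'}(t)\le-D/2$. Since $q\in U$, it follows that $g_t(q)=h(q)-a_t>-4\eta$. So source $t$ has value below $h(q)+2\eta$ at $q$, while all other sources have value at least $h(q)+10\eta$. Hence all of $Q_t$ is labeled $t$.

The vertices labeled $t$ form the petal cluster, with highway $Q_t$. The parent $z$ of its root lies outside $U$, so $h(z)\le a_t$. This completes (a). Each nonempty class of a portal source contains its portal and becomes a stray cluster rooted there. Stray clusters avoid $P$, since $P\cap U=Q_t$ in case (ii).

By Lemma~\ref{lem:assign}(a), each $x\in U$ has a path in its cluster whose offset plus length is at most $h(x)+\zeta_0$, where $\zeta_0=O(\eta\log^2n)$. In a stray cluster with root $u$, this gives $h'(x)+h(u)\le h(x)+\zeta_0$, and hence (M1). In a petal cluster, it gives \eqref{eq:m1} or \eqref{eq:m2} with an extra additive $\zeta_0$. By (a), the move has loss at most $\zeta_0+2\eta$.

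The same path shows that $g_t(x)\ge-2\zeta_0$ in the petal cluster of $t$. In case (i), $w(Q_t)\le h(t)-h(u)$, so the size of $x$ is at most $h(x)+h(t)-2a_t+\zeta_0+6\eta$. This gives (b).

The probability bound in (d) follows from the bound for $U$ and Lemma~\ref{lem:assign}(c). Finally, the $g_t$ are $4$-Lipschitz. If $x$ is $(8\eta+8\ell(e))$-clear, then $x$ and $y$ are $8\eta$-clear in the same way, and (c) keeps them together.
\end{proof}

\paragraph{The algorithm.} Each level begins by shortening the highways as in Algorithm~\ref{alg:exact}. For each shortening we compute a fresh frame and use Lemma~\ref{lem:carve}(ii). By part (a) of that lemma, all resulting highways have weight at most $\frac45w(P)$.

We then run Algorithm~\ref{alg:batch} on all clusters. We run it again on the stray clusters that it creates, and so on, for $C\log n$ \emph{phases} in total. A vertex \emph{finishes} the level when Algorithm~\ref{alg:batch} puts it in a petal cluster, or stops while the vertex is in $Y$. After the last level, we add the tree of a fresh frame of each cluster to $T$.

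\begin{algorithm}[ht]
\caption{\textsc{BatchedPetals}$((Y,P),D)$}\label{alg:batch}
Compute one frame, which is kept throughout. Set $\lambda\gets e^{-R/2D}/(10n)$.\\
\While{$\lambda\le1$}{
 \For{$C\log n$ batches}{
  Make each $t\in Y$ a candidate independently with probability $\min\{1,\lambda e^{h(t)/2D}\}$.\\
  For each candidate $t$, draw $r_t\sim\Exp(D)$ and set $a_t\gets h(t)-r_t$.\\
  \lIf{some candidate has $a_t<D$}{stop.}
  With all candidates as sources, let $K$ be the set of candidates $t$ with $\tilde f_{-t}(t)\ge h(t)+D/4$.\\
  Carve $K$ by Lemma~\ref{lem:carve}(i) and let $Y$ be the remainder.
 }
 $\lambda\gets2\lambda$.
}
\end{algorithm}

By \eqref{eq:fg}, the set $K$ satisfies the hypothesis of Lemma~\ref{lem:carve}. A candidate $t$ is certainly kept if $g_{t'}(t)\le-D$ for all other candidates $t'$.

We will show that all sizes are at most $R/12$ at the start of each level. Then a level has $O(\log\log n)$ rounds of shortening and $O(\log^3n)$ batches. So $N=O(\log^4n)$, independently of $\eta$.

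\paragraph{The first property.} Each move has loss at most $D/(5N)\le h(x)/N$ on the removed vertices. Computing a frame increases $h$ by a factor of at most $1+\epsilon\le1+1/N$, and discarding a frame does not increase it. Backward induction with Lemma~\ref{lem:move} therefore gives \eqref{eq:root} with $4(1+1/N)^N\le4e$ in place of $4$. For the same reason, $h$ stays below $eR/12\le R/4$ throughout a level, as Lemma~\ref{lem:carve} requires.

\paragraph{Analysis of one batch.} Define
\[
\Lambda(x)=\lambda\sum_{t\in Y}e^{(b_t(x)-h(t)/2)/D}.
\]
Call a batch \emph{light} if $\Lambda(x)\le1/10$ for all $x\in Y$. In a light batch, $\lambda e^{h(t)/2D}\le\Lambda(t)<1$, because $b_t(t)=h(t)$. So $t$ is a candidate with apex height $a$ with density
\begin{equation}\label{eq:dens}
\frac\lambda D\,e^{(a-h(t)/2)/D}\qquad(a<h(t)).
\end{equation}
In particular, the expected number of candidates with $a_t<b_t(x)+s$ is at most $e^{s/D}\Lambda(x)$.

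\begin{lemma}[One Batch]\label{lem:batch}
In a light batch, the following hold for each $x\in Y$.
\begin{enumerate}
\item[(a)] The vertex $x$ finishes with probability at least $\Lambda(x)/5$.
\item[(b)] For $s\le D$, the probability that the batch carves and $x$ is not $s$-clear is $O(s/D)\Lambda(x)$.
\item[(c)] Let $S$ be the new size of $x$ if $x$ finishes, and $0$ otherwise. Then $\E[S]=O(D)(1+\kappa(Y,D))\Lambda(x)$, and $\Pr[S>r]=O(ne^{-r/4D})$ for $r>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\mathcal E_t$ be the event that $t$ is a candidate with $a_t<b_t(x)-D$, and that every other candidate $t'$ has $a_{t'}\ge b_{t'}(x)$ and $a_{t'}\ge b_{t'}(t)+D$. These events are disjoint. By independence, their total probability is at least $e^{-1}\Lambda(x)(1-\frac1{10}-\frac e{10})\ge\Lambda(x)/5$.

Suppose $\mathcal E_t$ occurs and the batch does not stop. Then $b_t(x)>D$, so $b_t(x)=\rho_t(x)$ and $g_t(x)>D$. All other candidates have $g_{t'}(x)\le0$ and $g_{t'}(t)\le-D$. So $t\in K$, and $x$ joins its petal cluster by Lemma~\ref{lem:carve}(c).

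(b) Fix $\gamma\ge0$. By \eqref{eq:dens} and $\rho_t\le b_t$, the expected number of candidates with $|g_t(x)-\gamma|\le s$ is at most $2e(s/D)\Lambda(x)$. If $x$ is not $s$-clear, then one of two things happens. Either some candidate has $|g_t(x)|\le s$, or two distinct candidates have $g_t(x)>0$ and $|g_{t'}(x)-g_t(x)|\le s$. For the first event, take $\gamma=0$. For the second, condition on $(t,a_t)$ and take $\gamma=g_t(x)$. The total probability is at most $2e(s/D)(\Lambda(x)+\Lambda(x)^2)$.

(c) If $x$ finishes, then \eqref{eq:size} bounds its size for some candidate $t$ with $a_t\le b_t(x)+D$. For a petal cluster this is Lemma~\ref{lem:carve}(b). If the batch stops, take a candidate with $a_t<D$. In both cases $S\le S_t:=\sigma_t+2(b_t(x)+D-a_t)$.

By \eqref{eq:dens}, the density of such candidates is at most $e\Lambda(x)$ times the law in which $t\sim\pi_x$ and, independently, $b_t(x)+D-a_t\sim\Exp(D)$. Summing over these candidates and using Lemma~\ref{lem:gibbs} gives
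\[
\E\Big[\sum S_t\Big]\le e\Lambda(x)\,D\,(6+4\kappa(Y,D)),\qquad\E\Big[\sum e^{S_t/4D}\Big]\le2e\Lambda(x)\,e^{1+\kappa(Y,D)}=O(n).
\]
Markov's inequality gives the tail bound.
\end{proof}

\paragraph{Failure is unlikely.} We say that the execution \emph{fails} if Lemma~\ref{lem:assign} fails, a batch is not light, a vertex does not finish a level, or a size exceeds $R/12$ at the start of a level. We bound the probability that each of these is the first failure. The first is unlikely by Lemma~\ref{lem:assign}.

The first batch of a phase is light by the choice of $\lambda$. While $\lambda$ is fixed, $\Lambda(x)$ cannot increase. This is because $Y$ shrinks and distances grow, while $h$ and the tree stay the same. Suppose $x\in Y$ still has $\Lambda(x)>1/20$ when $\lambda$ is about to double. Then $x$ has survived $C\log n$ batches, each of which finished it with probability at least $1/100$. So w.h.p.\ all batches are light. Since $\Lambda(p)\ge\lambda$, every call of Algorithm~\ref{alg:batch} then stops before $\lambda$ exceeds $1$.

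A vertex enters a stray cluster only if it is not $8\eta$-clear. By Lemma~\ref{lem:batch}(a) and (b), in each batch this is no more likely than finishing. So each phase finishes $x$ with probability at least $1/2$, and w.h.p.\ all vertices finish.

The sizes are at most $R/12$ at level $L$. The tail bound in Lemma~\ref{lem:batch}(c), with $r=R/24$, shows that w.h.p.\ the same holds at each later level.

For large $C$, the total failure probability is thus at most $1/(nW)$. If the algorithm cannot continue, it returns an arbitrary spanning tree. In the analysis, we stop at the first failure, regard all vertices as finished, and set all later sizes to $0$.

\paragraph{The second property.} Fix $e=xy$ and put $s=8\eta+8\ell(e)$. We may assume $w(e)\le D/20$, as the claim is trivial otherwise. Then $s\le D$. Note that $(s/D)\min\{1,\ell(e)/\eta\}=O(w(e)/D)$.

In a shortening, $x$ fails to be $s$-clear with probability $O(s/w(P))$. By Lemma~\ref{lem:carve}(d), the edge is separated with probability $O(w(e)/w(P))$. These terms sum to $O(w(e)/D)$ as before.

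In a batch, Lemmas~\ref{lem:carve}(d) and~\ref{lem:batch}(b) bound the probability by $O(w(e)/D)\Lambda(x)$. By Lemma~\ref{lem:batch}(a), this is $O(w(e)/D)$ times the probability that $x$ finishes in this batch. Since $x$ finishes only once, all batches of all phases contribute $O(w(e)/D)$.

\paragraph{The third property.} Let $Y_l$ be the set $Y$ at the start of the batch in which $x$ finishes level $l$. Sum Lemma~\ref{lem:batch}(c) over the batches, and use part (a) to replace $\Lambda(x)$ by the probability of finishing. We get
\[
\E[s_{l-1}(x)]=O(2^l)\,\E[1+\kappa(Y_l,2^l)],
\]
where $\kappa$ is read as $0$ if a failure leaves $Y_l$ undefined. The sets $Y_l$ are nested, so Lemma~\ref{lem:tele} gives the third property.

\section{Tight Low-Stretch Spanning Trees}\label{sec:tree}

\paragraph{Correctness.} Fix an edge $e=xy$. Let $l$ be the smallest index such that $x$ and $y$ share a cluster of $\C_l$. By the first property, $\dist_T(x,y)=O(s_l(x)+s_l(y))$. Given the choices up to $\C_l$, the index equals $l$ with probability $O(w(e)/2^l)$. For $l\ge1$ this is the second property, and for $l=0$ it holds because $w(e)\ge1$. By the third property,
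\[
\E[\dist_T(x,y)]\le O(w(e))\sum_{l=0}^L\frac{\E[s_l(x)+s_l(y)]}{2^l}=O(w(e)\log(nW)).
\]
For the algorithm of Section~\ref{sec:approx}, failures add at most $nW\cdot\frac1{nW}\le w(e)$. Summing along a shortest path gives the bound for every pair of vertices.

\paragraph{Sequential implementation.} Let $W=\mathrm{poly}(n)$. We round all weights up to powers of two, which costs a factor $2$ in the stretch. There are then $O(\log n)$ distinct lengths. Dijkstra's algorithm can keep one FIFO queue per length \cite{OMSW10,KMP11}, and one more for a sorted list of sources. We store the queue heads in a dynamic fusion node, which supports updates and minimum queries on $O(\log n)$ integers in constant time \cite{PT14}. Dijkstra's algorithm then runs in linear time.

To find $\Petal(t,a)$, start from the ancestors $q$ of $t$ with $h(q)>a$, using keys $h(q)/2$. Scan a vertex $x$ only if its key is below $h(x)-a/2$. This is correct by Lemma~\ref{lem:geo}(c). A second run computes the frame of the new cluster. Both runs take time linear in the total degree of the petal. In level $l$, a vertex $x$ enters a new cluster $O(1+s_l(x)/2^l)$ times.

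To draw targets, group $Y$ into classes by $i=\lfloor h(t)/2D\rfloor$, with constant-time deletion. Choose a class with probability proportional to $e^i$ times its cardinality, scanning down from the highest nonempty class. Then choose a uniform member $t$ and accept it with probability $e^{h(t)/2D-i-1}$, repeating on rejection. A draw takes expected time $O(1+\log|Y|)$, because the classes more than $\log|Y|+k$ below the top have total probability $O(e^{-k})$.

There are at most $n-1$ carvings overall, and one further draw per cluster and level. Setting up the classes costs $O(1+s_l(x)/2^l)$ per vertex $x$. By the third property, the total expected time is $O(m\log n)$.

\paragraph{Parallel, distributed and streaming implementation.} We process all clusters together, by deleting the edges between them and sharing the virtual vertices. The algorithm of Section~\ref{sec:approx} then consists of $\tO(1)$ operations of two kinds.

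The first kind is a $(1+1/\mathrm{polylog}(n))$-approximate SSSP tree in a reweighted subgraph of $G$ with at most two virtual vertices. The second is an aggregation over neighborhoods, over clusters, or over the subtrees and root paths of a forest. For example, the offsets for a set of petals are given by subtree minima of the $a_t$.

Both kinds of operation take $\tO(m)$ work and $\tO(1)$ depth in the PRAM model, and $\tO(\sqrt n+\mathrm{HopDiam}(G))$ rounds in the CONGEST model \cite{RGH22,GZ22}. In the semi-streaming model, an approximate SSSP tree takes $\tO(1)$ passes and $\tO(n)$ space \cite{BFKL21}. There we store $\tO(1)$ words per vertex. These describe all forests and virtual edges, and determine the current length of an edge when it is read. This proves items 2--4 of Theorem~\ref{thm:main}.

\paragraph{Arbitrary weights.} It remains to remove the bound on $W$ from item 1. Round the weights up to powers of two and let $M=n^2$. We work in stages with decreasing index $j$. Stage $j$ receives rooted \emph{pieces} $(X,p)$ with $\dist_X(p,\cdot)\le M^j$. We begin with the single piece $V$ and a sufficiently large $j$.

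In each piece, contract the edges lighter than $M^{j-2}$ and ignore those heavier than $M^j$. Run Algorithm~\ref{alg:exact} from $p$ on the rescaled graph, obtaining a tree $T'$. Let $\Delta=M^{j-1}/2$, and cut the real line into intervals of length $\Delta$ with a uniformly random offset. An edge of $T'$ is a \emph{connector} if the distances in $T'$ from $p$ to its endpoints lie in different intervals.

Add the connectors to $T$. The components of $T'$ without the connectors, once uncontracted, are the pieces of stage $j-1$. Each is rooted at $p$, or at its endpoint of the connector leading toward $p$. Its radius is at most $\Delta+nM^{j-2}\le M^{j-1}$.

All edges added in later stages have weight at most $M^{j-1}$. So \eqref{eq:root}, applied to $T'$, gives
\begin{equation}\label{eq:piece}
\dist_T(x,p)\le4\dist_X(x,p)+nM^{j-1}\quad\text{in every piece of stage }j.
\end{equation}
Suppose that stage $j$ separates an edge $e=xy$. The $x$--$y$ paths in $T$ and in $T'$ use the same connectors. In every piece of stage $j-1$ that they visit, except the topmost, they run to the root of the piece. By \eqref{eq:piece} for stage $j-1$, the part in $T$ is at most four times the part in $T'$, plus $5nM^{j-2}$. The topmost piece contributes $O(\Delta)$. Hence $\dist_T(x,y)\le4\dist_{T'}(x,y)+O(\Delta)$.

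Given $T'$, separation has probability at most $\dist_{T'}(x,y)/\Delta$. So a stage with $M^{j-2}\le w(e)\le M^j$ contributes $O(\E[\dist_{T'}(x,y)])=O(w(e)\log n)$ to the expected distance. There are at most three such stages. Earlier stages contract $e$. If $e$ is still inside a piece once $M^j<w(e)$, then \eqref{eq:piece} gives $\dist_T(x,y)=O(w(e))$.

For the running time, stage $j$ needs only the unseparated edges with weights in $[M^{j-2},M^j]$, and we skip stages that have none. Lighter edges have never been separated. The contracted vertices are therefore components in Kruskal's algorithm, and can be found in advance. Order the vertices so that all these components are intervals, and keep the roots in a search tree. We can then test in time $O(\log n)$ whether a contracted vertex contains a root. Each edge takes part in at most three stages, so the total expected time is $O(m\log n)$. This completes the proof of Theorem~\ref{thm:main}.

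\appendix

\section{Related Work}\label{sec:related}

\paragraph{Petal decompositions.} Petals, halved highways and the resulting constant bound on distances to the root come from \cite{AN19}, which builds on \cite{EEST08,ABN08}. Our shortening is a variant of the special first petal of \cite{AN19}.

The proof in \cite{Haj26} also uses petals around a halved shortest path. It too favors targets far from the root and telescopes ratios of local volumes. It optimizes one tree against given edge demands, using truncated radii and an entropy argument, and obtains a distribution by multiplicative weights. Our algorithm samples the distribution directly.

\paragraph{Averaging over scales.} Carving with memoryless radii goes back at least to \cite{Bar96}, and telescoping local growth rates is central to \cite{FRT04}. Lemmas~\ref{lem:gibbs} and~\ref{lem:tele} are a form of the averaging argument for random shifts in \cite{HW16,CD21,KPR25}, arranged to work in shrinking induced subgraphs.

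\paragraph{Other fast constructions.} Expected stretch $O(\log^3n)$ was obtained in the CONGEST model in \cite{BEGL19}. Deterministic parallel and distributed algorithms with polylogarithmic average stretch appear in \cite{REGH22}. Shortest path trees under randomly perturbed weights give expected stretch $O(\log^5n)$ in time $\tO(m)$ \cite{DHP26}.

\section{Proof of Lemma~\ref{lem:strong}}\label{sec:smooth}

The argument is due to \cite{RHM23}. Let $d$ be the distance in $H$. Call a function $h\ge0$ \emph{tree-like} if it vanishes at the source and every other vertex $v$ has a neighbor $u$ with $h(v)\ge h(u)+\ell(uv)$. Call it \emph{$(\alpha,\beta)$-smooth} if $h(v)-h(u)\le\alpha d(u,v)+\beta$ for all $u,v$. The distances in an approximate SSSP tree are tree-like and $(1,\mathrm{poly}(n))$-smooth.

Let $h$ be tree-like and $(\alpha,\beta)$-smooth, with $1\le\alpha\le2$. Put $\gamma=\Theta(\epsilon/\log n)$, $\alpha'=\alpha+\gamma$ and $\omega=12\beta/\gamma$. Take two partitions of the real line into intervals of length $\omega$, shifted against each other by $\omega/2$.

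For partition $k\in\{1,2\}$, let $c(v)$ be the left end of the interval containing $h(v)$. Keep the edges $uv$ with $c(u)=c(v)$, and give them length $\alpha'\ell(uv)$. Join a new vertex to each $v$ by an edge of length $h(v)-c(v)+\omega$. A $(1+\gamma/48)$-approximate SSSP tree from the new vertex has additive error at most $\beta/2$. Let $h_k(v)$ be the distance in this tree plus $c(v)-\omega$, and set $h'=\min\{h,h_1,h_2\}$.

The function $h'$ is tree-like. If $h'(v)=h(v)$, the old neighbor works. Otherwise the parent of $v$ in the relevant tree works.

Next, $h'(v)\le h(z)+\alpha'd(z,v)+\beta/2$ for all $z,v$. If $d(z,v)\ge\beta/\gamma$, this follows from the smoothness of $h$. Otherwise $h$ stays within less than $3\beta/\gamma$ of $h(z)$ along a shortest $z$--$v$ path, so one of the two auxiliary graphs contains that path. On the other hand, every $u$ has some $z$ with $h'(u)\ge h(z)+\alpha'd(z,u)$. By the triangle inequality, $h'$ is $(\alpha',\beta/2)$-smooth.

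After $O(\log n)$ repetitions, we have $\alpha\le1+\epsilon/2$ and $\beta\le\epsilon/4$. Then $h$ is tree-like and $(1+\epsilon)$-Lipschitz. For each $v$, choose a neighbor $u$ that witnesses tree-likeness and set $\ell'(uv)=h(v)-h(u)$. Set $\ell'=(1+\epsilon)\ell$ on all other edges. Under $\ell'$, the chosen edges form a shortest path tree with distances $h$. \qed

\end{document}
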